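# Morse boundaries of mapping class groups and the topology of ending lamination space

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $S$ have genus $g$ and $p$ punctures, and put $n=3g-4+p\ge1$. We prove that the Morse boundary of the mapping class group is $(n-1)$-connected, and that its first nonzero reduced Čech cohomology lies in degree $n$ and has infinite rank. We also show that Gabai's connectivity theorem for ending lamination space is sharp for every surface. For $g\le2$ we identify both spaces. Ending lamination space is the $n$-dimensional Nöbeling space, as conjectured by Hensel and Przytycki, and the Morse boundary is a direct limit of $n$-dimensional Menger compacta.

## 1. Introduction

Let $S=S_{g,p}$ be orientable, with $\xi=3g-3+p\ge2$, and put $n=\xi-1$. Write $\partial_*$ for the Morse boundary of $\mathrm{Mod}(S)$ with the direct limit topology. Write $\mathcal{EL}$ for the space of ending laminations, which is the Gromov boundary of the curve graph.

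Fioravanti, Karrer, Sisto and Zbinden [FKSZ] found the first nonzero Čech cohomology of the Morse boundary of a cusped hyperbolic manifold group. They posed the problem of computing this cohomology for mapping class groups. The previous results are as follows.

* Chaika and Hensel [ChH] proved that $\partial_*$ is path-connected for closed surfaces of large genus. Cordes [Co], using [LS], found high-dimensional spheres in $\partial_*$ for suitable surfaces.
* Gabai [Ga] proved that $\mathcal{EL}$ is $(n-1)$-connected and locally $(n-1)$-connected.
* Hensel and Przytycki [HP] conjectured that $\mathcal{EL}$ is the $n$-dimensional Nöbeling space, the set of points of $\mathbb R^{2n+1}$ with at most $n$ rational coordinates. They proved this for $n=1$, and Gabai proved it in genus zero.
* Improving a bound of Gabai (see also [BB]), Hamenstädt [Ham] proved $\dim\mathcal{EL}\le \operatorname{vcd}\mathrm{Mod}(S)-1$ and expected this to be sharp. For $g\ge2$ her bound is $4g-6$ if $p=0$, and $4g-5+p$ if $p>0$.

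Below, $\check H^*$ is reduced Čech cohomology and $R$ is any nonzero commutative ring.

**Theorem A.** *For every $S$ with $\xi\ge2$:*

1. *The space $\partial_*$ is $(n-1)$-connected, and $\check H^i(\partial_*;R)=0$ for $i<n$.*
2. *For both $\partial_*$ and $\mathcal{EL}$, the Hurewicz image of $\pi_n$ has infinite rank, and $\check H^n(\,\cdot\,;R)$ contains a free $R$-module of infinite rank.*

**Theorem B.** *We have $n\le\dim\partial_*\le\dim\mathcal{EL}$. If $g\le2$, then $\dim\mathcal{EL}=n$. If $g\geq 2$, then $\dim\mathcal{EL}\le4g-6+p$.*

Let $\mu^n_\infty$ be the direct limit of a sequence of $n$-dimensional universal Menger compacta, each embedded as a Z-set in the next.

**Theorem C.** *Suppose $g\le2$.*

1. *The space $\mathcal{EL}$ is homeomorphic to the $n$-dimensional Nöbeling space.*
2. *The space $\partial_*$ is homeomorphic to $\mu^n_\infty$.*

Thus for $g\le 2$ the reduced Čech cohomology of $\partial_*$ is nonzero exactly in degree $n$. For $g\ge3$ we do not determine the exact dimension, or the cohomology in degrees $n<i\le4g-6+p$.

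Alexander duality and Harer's description of the curve complex suggest that the cohomology of $\mathcal{EL}$ should first appear in degree $\operatorname{vcd}-1$; compare [Ga, §19]. Theorem A shows that this is false whenever $\operatorname{vcd}-1>n$. The reason is that a reflection of $S$ fixes an $n$-sphere of non-filling laminations, and spheres in $\partial_*$ can link it. Theorem B shows that Hamenstädt's bound is never sharp when $g\ge2$ and $p\ge1$.

Three ideas come from earlier work. The boxes in §3 are a variant of Gabai's markers. Concatenating finitely many models without backtracking, as in §4, is the method used for paths in [ChH]. Moving discs towards non-filling laminations, as in §7, follows [HP] and [Ga].

## 2. Background

### Laminations

Fix a hyperbolic metric on $S$. Laminations are compact and geodesic. We regard them as subsets of the projective tangent bundle $PT(S)$, where they all lie in one compact set. Two laminations *cross* if they intersect transversally. Non-crossing passes to Hausdorff limits.

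Let $ML\cong\mathbb R^{2\xi}$ be measured lamination space, and let $P\cong S^{2n+1}$ be its projectivization. If $\lambda_k\to\lambda$ in $P$, every Hausdorff limit of the supports of the $\lambda_k$ contains the support of $\lambda$.

A minimal lamination $\nu$ other than a curve fills a subsurface. The non-peripheral boundary components of that subsurface are the *boundary curves* of $\nu$. If there are none, $\nu$ is an ending lamination. A measured lamination that crosses a boundary curve of $\nu$ also crosses $\nu$.

Let $F\subset P$ be the dense set of laminations supported on ending laminations. The forgetful map $u:F\to\mathcal{EL}$ is continuous and closed. Each fibre $\Delta(\eta)=u^{-1}(\eta)$ is a simplex of dimension at most $n$, and every point of $P\setminus\Delta(\eta)$ crosses $\eta$. See [Ga, §1] and [PH] for this background.

By [Ga], $\mathcal{EL}$ is Polish, finite-dimensional, $(n-1)$-connected and locally $(n-1)$-connected. We use two standard consequences of local connectivity.

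* **(G1)** Every open cover $\mathcal W$ has an open refinement $\mathcal W'$ with the following property. Suppose the vertices of a complex of dimension at most $n$ are mapped to $\mathcal{EL}$, with the vertices of each simplex going into one member of $\mathcal W'$. Then the map extends so that each simplex goes into one member of $\mathcal W$.
* **(G2)** A map from a sphere of dimension less than $n$ is joined by a small homotopy to every sufficiently close map.

Finitely many normalized intersection numbers embed $P$ as a polyhedron in a Euclidean space, with every $\Delta(\eta)$ convex. Fix a neighbourhood retraction $r_P$ onto $P$.

A family $\mathcal V$ of open subsets of $P$ is *admissible* if every $\Delta(\eta)$ lies in a member. A map $f:K\to P$ is a *$\mathcal V$-lift* of $e:K\to\mathcal{EL}$ if, for each $t$, some member contains both $f(t)$ and $\Delta(e(t))$.

For a finite complex $K$, this is an open condition on $(f,e)$, because $u$ is closed. Lifts always exist: triangulate $K$ finely, send each vertex $v$ into $\Delta(e(v))$, extend affinely, and apply $r_P$.

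### The curve graph

The curve graph $X$ is hyperbolic [MM], and the mapping class group acts on it acylindrically [Bo]. Let $\mathcal T$ be Teichmüller space, so that $\mathcal T\cup P$ is a closed ball.

Klarreich [Kl] proved that $\partial X=\mathcal{EL}$. Moreover, a sequence of curves converges to $\eta\in\partial X$ exactly when all its accumulation points in $P$ lie in $\Delta(\eta)$. The same holds for a sequence in $\mathcal T$ and its shortest curves.

Let $\Gamma$ be the group of pure mapping classes acting trivially on $H_1(S;\mathbb Z/3)$. It is torsion-free and has finite index. Let $M$ be Harvey's bordification of $\mathcal T$; see [Iv]. It is a contractible manifold with interior $\mathcal T$, on which $\Gamma$ acts freely and cocompactly. Its boundary is homotopy equivalent to the curve complex. Give $M$ an invariant triangulation and path metric.

Choose an equivariant function $\pi:M\to X$ assigning a shortest or pinched curve. It is bounded on each simplex. Fix $y_*\in M$, and put $o=\pi(y_*)$ and $|x|=d(o,x)$. We write $(x|y)_z$ for Gromov products. We write $[x,\eta)(t)$ for the point at time $t$ on a uniform $(1,c)$-quasigeodesic ray from $x$ to $\eta$. Changing the ray causes only a uniformly bounded error.

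A function $\rho:Y\to X$ is *$c$-continuous* if every point has a neighbourhood whose image has diameter at most $c$.

**Lemma 2.1.** *Given $c,k$ there is $c'$ with the following property. Let $Y$ be a simplicial complex of dimension at most $k$, and let $\rho:Y\to X$ be $c$-continuous. Every continuous map $f$ from a subcomplex to $M$ with $d(\pi f,\rho)\le c$ extends continuously over $Y$ with $d(\pi f,\rho)\le c'$.*

*Without prescribed values, the same holds for separable metric spaces $Y$ of dimension at most $k$.*

*Proof.* A sphere in $M$ whose $\pi$-image has bounded diameter bounds a disc with the same property, with uniform control on the bound. To see this, push the sphere into $\mathcal T$ along a collar and cone it to one of its points by Teichmüller geodesics. These project to uniform unparametrized quasigeodesics [MM].

Now subdivide $Y$ until $\rho$ has diameter at most $c$ on each simplex, and extend skeleton by skeleton. For a metric space, first map to the nerve of a fine cover. ∎

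### The Morse boundary

An *$L$-ray* is a sequence $1=h_0,h_1,\dots$ in $\Gamma$, with steps of word length at most $L$, such that
$$|h_jo|-|h_io|\ge (j-i)/L-L\qquad(i\le j).$$
Let $K_L\subset\mathcal{EL}$ be the set of limits of the sequences $h_io$.

A quasigeodesic in $\Gamma$ is Morse exactly when it projects to a quasigeodesic in $X$, and the constants determine each other. This gives the following known facts [DT, ABD, Co, CoH].

* **(M1)** The sets $K_L$ are compact, and $\partial_*=\varinjlim K_L$. Every compact subset of $\partial_*$ lies in some $K_L$.
* **(M2)** The orbit map quasi-isometrically embeds the union of all $L$-rays in $X$.
* **(M3)** Points of $K_L$ are uniquely ergodic. Hence $u^{-1}$ defines a continuous map $j:\partial_*\to P$.

## 3. Avoiding non-filling laminations

A set $A$ of minimal laminations is *saturated* if it contains

1. every minimal sublamination of a Hausdorff limit of elements of $A$, and
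2. every boundary curve of an element of $A$.

Finite unions and arbitrary intersections of saturated sets are saturated.

Let $\Lambda(A)\subset ML$ consist of $0$ and the measured laminations all of whose components belong to $A$. A measured lamination has at most $\xi$ components, so $\Lambda(A)$ is a closed cone. We use the same symbol for its projectivization.

In the next theorem we allow geodesic boundary and any complexity $\xi\ge0$. Laminations lie in the interior of the surface.

**Theorem 3.1.** *If $A'\subset A$ are saturated and contain the same ending laminations, then the pair $(ML\setminus\Lambda(A'),\,ML\setminus\Lambda(A))$ is $(\xi-1)$-connected.*

*Proof.* We induct on $\xi$, the case $\xi=0$ being vacuous. Since $(ML,ML\setminus0)$ is $(2\xi-1)$-connected, we may use the following consequence for simpler surfaces:

$(*)$ If $A$ contains no ending lamination, then $(ML,ML\setminus\Lambda(A))$ is $(\xi-1)$-connected.

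**Reduction.** Consider the saturated sets $B$ between $A'$ and $A$ for which $(ML\setminus\Lambda(B),ML\setminus\Lambda(A))$ is $(\xi-1)$-connected. By compactness of discs, this family is closed under intersections of chains. Take a minimal member $B$, and suppose $B\ne A'$.

We will find a saturated $B'$ with $A'\subset B'\subsetneq B$. Put
$$U=ML\setminus\Lambda(B'),\qquad D=\Lambda(B)\setminus\Lambda(B').$$
We will also find an open set $O$ with $D\subset O\subset U$ such that $(O,O\setminus D)$ is $(\xi-1)$-connected. Since $U$ is the union of the open sets $O$ and $U\setminus D$, the pair $(U,U\setminus D)$ is then $(\xi-1)$-connected. This contradicts minimality.

**Boxes.** A *box* is the set of geodesics of $\mathbb H^2$ with one endpoint in each of two disjoint open intervals. A lamination *occupies* a box if at least three leaves of its lift lie in it. This is an open condition in the Hausdorff topology. A minimal lamination other than a curve has no isolated leaves, so it occupies every box containing one of its leaves.

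If a boundary curve of $\nu$ occupies a box, then so does $\nu$. Indeed, the middle one of the three lifts bounds a lift of the subsurface filled by $\nu$. On that side, the common perpendicular to the next of the three lifts crosses the lifted subsurface, and hence crosses a leaf of $\nu$. This leaf separates the two lifts, so it lies in the box.

**A Baire argument.** Call an element of $B$ *core* if it is not a boundary curve of an element of $B$. Since $A'$ is saturated, $B\setminus A'$ contains a core element.

Let $\widehat A'\subset PT(S)$ be the closure of the union of the elements of $A'$. Any minimal lamination meeting $\widehat A'$ belongs to $A'$. Let $C$ be the closure of the union of the core elements, with $\widehat A'$ removed. It is nonempty and locally compact.

The directions tangent to recurrent geodesics form a dense $G_\delta$ in $C$. A recurrent leaf of a lamination lies in a minimal sublamination. So each such direction lies on an element of $B\setminus A'$, and that element is a curve or has a boundary curve.

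There are only countably many curves. By Baire's theorem, there are a curve $\gamma$ and an open set $\Omega\subset PT(S)\setminus\widehat A'$ meeting $C$ such that one of the following holds.

* **(a)** $\Omega\cap C\subset\gamma$.
* **(b)** Some $\nu\in B$ meets $\Omega$ and has $\gamma$ as a boundary curve, and no geodesic tangent to a point of $\Omega\cap C$ crosses $\gamma$.

**Coordinates.** Let $S_i$ be the one or two components of $S$ cut along $\gamma$, and put $ML'=\prod ML(S_i)$. Dehn–Thurston coordinates [PH] identify $ML$ with $\mathbb C\times ML'$, so that $t\gamma+\lambda'$ corresponds to $(t,\lambda')$ for $t\ge0$.

Let $O'\subset ML'$ be open. Every neighbourhood of $[0,\infty)\times O'$ contains an open copy of $\mathbb C\times O'$, embedded so as to fix $[0,\infty)\times O'$. To obtain it, shrink the rays normal to $[0,\infty)$ by a continuous function of their foot points in $[0,\infty)\times O'$. In the same way, every neighbourhood of $(0,\infty)\times ML'$ contains a copy of $\{\operatorname{Re}z>0\}\times ML'$.

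**Case (a).** The curve $\gamma$ is the only core element meeting $\Omega$. Put $B'=B\setminus\{\gamma\}$. Condition 2 of saturation holds because $\gamma$ is core.

To check condition 1, suppose that elements $\lambda_k\in B'$ have a Hausdorff limit containing $\gamma$. Take a box around a lift of $\gamma$, all of whose geodesics pass through $\Omega$. For large $k$, the lamination $\lambda_k$ occupies this box: take a leaf very close to the lift and translate it along the lift. By the property of boxes above, some core element other than $\gamma$ meets $\Omega$, which is impossible. So $B'$ is saturated.

Let $B_i$ consist of the elements of $B'$ lying in $S_i$. It is saturated in $S_i$. It contains no ending lamination of $S_i$, since $\gamma$ is core. We have
$$D=(0,\infty)\times\prod\Lambda(B_i),\qquad (0,\infty)\times ML'\subset U.$$
So we can choose $O$ such that, apart from a factor $(0,\infty)$, the pair $(O,O\setminus D)$ is the product of pairs
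$$(\mathbb R,\mathbb R\setminus0)\times\prod\big(ML(S_i),\,ML(S_i)\setminus\Lambda(B_i)\big).$$
The product of an $(a-1)$-connected pair and a $(b-1)$-connected pair is $(a+b-1)$-connected. Now apply $(*)$ and the identity $1+\sum\xi(S_i)=\xi$.

**Case (b).** Take a small box around a leaf of $\nu$ through $\Omega$. Let $B'$ consist of the elements of $B$ that do not occupy it. This set is saturated and omits $\nu$. If the box is small enough, it contains $A'$ and $\gamma$.

We claim that, for a small enough box, no element of $D$ crosses $\gamma$. Otherwise there are non-crossing pairs $\lambda_k,\kappa_k\in B$ such that every Hausdorff limit of the $\lambda_k$ contains $\nu$, and each $\kappa_k$ crosses $\gamma$.

Each $\kappa_k$ then crosses $\nu$. A Hausdorff limit of the $\kappa_k$ therefore meets $\nu$ in $S$. It does not cross $\nu$, so it contains $\nu$. Thus $\kappa_k$ meets $\Omega$ for large $k$, and by (b) it is not core.

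Hence $\kappa_k$ is a boundary curve of a core element $\nu_k$, and $\nu_k$ also crosses $\gamma$. The same argument applied to the pairs $\kappa_k,\nu_k$ shows that $\nu_k$ meets $\Omega$ for large $k$. This contradicts (b) and proves the claim.

Put $O'=ML'\setminus\Lambda(B')$. Since $\gamma\in B'$, we have $[0,\infty)\times O'\subset U$ and $D=[0,\infty)\times D'$ for some $D'\subset O'$. Choose $O\cong\mathbb C\times O'$ as above. Both $O$ and $O\setminus D$ deformation retract along straight lines to $\{-1\}\times O'$. This completes the proof. ∎

For compact $D\subset P$, let $N(D)$ be the compact set of points of $P$ that fail to cross some element of $D$. Let $A(D)$ be the set of minimal laminations that fail to cross some element of $D$. Then $A(D)$ is saturated, and
$$D\subset\Lambda(A(D))\subset N(N(D)).$$
An ending lamination $\eta$ belongs to $A(D)$ exactly when $\Delta(\eta)$ meets $D$.

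**Proposition 3.2.** *Let $K$ be a finite complex of dimension at most $n$. Assign a saturated set $A_\tau$ to each simplex, with $A_\tau\subset A_\sigma$ whenever $\sigma\subset\tau$. Suppose that $f:K\to P$ satisfies $f(\tau)\cap\Lambda(A_\tau)=\emptyset$ for all $\tau$. Let $\mathcal V$ be admissible, and let $\mathcal W$ be an open cover of $\mathcal{EL}$.*

*Then $f$ is homotopic, through maps satisfying the same conditions, to a $\mathcal V$-lift of a map $e:K\to\mathcal{EL}$. Moreover, for $t\in\tau$, the point $e(t)$ lies in a member of $\mathcal W$ that meets $\mathcal{EL}\setminus A_\tau$.*

*Proof.* Refine $\mathcal W$ so that the $u$-preimage of the star of each $W\in\mathcal W$ lies in a member $V(W)$ of $\mathcal V$. Take $\mathcal W'$ from (G1). For each $\eta$, choose $W'\in\mathcal W'$ and $W\in\mathcal W$ with $\eta\in W'\subset W$. Then choose an open set $V_\eta$ with
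$$\Delta(\eta)\subset V_\eta\subset V(W),\qquad u(V_\eta\cap F)\subset W'.$$

The saturated set $A^+=A(P\setminus\bigcup V_\eta)$ contains no ending lamination. Apply Theorem 3.1 to $A_\tau\subset A_\tau\cup A^+$, one skeleton at a time. This homotopes $f$ into $\bigcup V_\eta$ and preserves the conditions.

Subdivide so that each small simplex maps into one $V_\eta$, and perturb so that the vertices map into $F$. By (G1), the map $u\circ f$ on the vertices extends to the required map $e$. ∎

For closed $Z\subset\mathcal{EL}$, let $D_Z$ be the closure of $u^{-1}(Z)$ in $P$, and put
$$O(Z)=P\setminus N(N(D_Z)).$$
This open set misses $\Lambda(A(D_Z))$ and meets $F$ in $u^{-1}(\mathcal{EL}\setminus Z)$. Also $O(Z\cup Z')=O(Z)\cap O(Z')$. Since $u$ is closed, we have:

$(\dagger)$ If a compact set $C\subset P$ misses $\Delta(\eta)$, then $C\subset O(Z)$ for some closed neighbourhood $Z$ of $\eta$.

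For an open cover $\mathcal U$ of $\mathcal{EL}$, the family $\widehat{\mathcal U}=\{O(\mathcal{EL}\setminus W):W\in\mathcal U\}$ is admissible.

**Corollary 3.3.** *Let $K$ be a finite complex of dimension at most $n$. Suppose that $e_0:K\to\mathcal{EL}$ has a $\widehat{\mathcal U}$-lift $f$ with image in $O(Z)$. Let $Z'\subset\operatorname{int}Z$ be closed in $\mathcal{EL}$. Then there is a map $e:K\to\mathcal{EL}\setminus Z'$ such that, for every $t$, the points $e_0(t)$ and $e(t)$ lie in intersecting members of $\mathcal U$.*

*Proof.* Subdivide so that, for each vertex $v$, there is $W_v\in\mathcal U$ such that $e_0$ maps the closed star of $v$ into $W_v$ and $f$ maps it into $O(\mathcal{EL}\setminus W_v)$. Put
$$Z_\tau=Z\cup\Big(\mathcal{EL}\setminus\bigcup_{v\in\tau}W_v\Big).$$
Apply Proposition 3.2 with $A_\tau=A(D_{Z_\tau})$, taking $\mathcal W$ to refine both $\mathcal U$ and $\{\operatorname{int}Z,\ \mathcal{EL}\setminus Z'\}$. ∎

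**Corollary 3.4.** *For every $\eta$, the space $\mathcal{EL}\setminus\{\eta\}$ is $(n-1)$-connected.*

*Proof.* Fill a sphere of dimension less than $n$ by a disc $e_0$ in $\mathcal{EL}$. Take a $\widehat{\mathcal U}$-lift for a fine cover $\mathcal U$. Since $n+\dim\Delta(\eta)<2n+1$, we may perturb the lift off $\Delta(\eta)$. By $(\dagger)$ and Corollary 3.3, there are discs arbitrarily close to $e_0$ that miss $\eta$. Restore the boundary values using (G2). ∎

## 4. Connectivity of the Morse boundary

We now convert discs in $\mathcal{EL}$ into uniformly Morse discs. The key point is that, by compactness of $P$, finitely many models suffice for moving away from $o$.

Triangulate $M\times[0,1]$ invariantly, with the given triangulation at both ends, and let $M'$ be its $n$-skeleton. Define $\pi$ on $M'$ through the projection to $M$.

A map $\psi$ from an invariant subcomplex of $M'$ to a $\Gamma$-space has *finite type* if, for each simplex $\tau$, there are only finitely many maps $h^{-1}\psi h|_\tau$ with $h\in\Gamma$. We call these maps its *patterns*. A map $\psi$ to $\mathcal{EL}$ is *outward* if $(o|\psi(y))_{\pi y}$ is bounded.

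**Lemma 4.1.** *Let $\mathcal E\subset\mathcal{EL}$ be $\Gamma$-invariant, with $\mathcal E\setminus\{\eta\}$ nonempty and $(n-1)$-connected for every $\eta\in\mathcal{EL}$. Every outward map of finite type from an invariant subcomplex of $M'$ to $\mathcal E$ extends to such a map on $M'$.*

*Proof.* Add one orbit $\Gamma\tau$ of simplices at a time. Fix one of the finitely many boundary patterns $e:\partial\tau\to\mathcal E$, and let $\Gamma_e$ be the set of $h$ that produce it. By outwardness, $(h^{-1}o|e(y))_o$ is bounded for $h\in\Gamma_e$ and $y\in\partial\tau$.

Let $C\subset P$ be the closure of the set of curves $h^{-1}o$ with $h\in\Gamma_e$. If $\lambda\in C\cap F$, Klarreich's theorem gives $u(\lambda)\notin e(\partial\tau)$. So for every $\lambda\in C$ we can choose an extension $e_\lambda:\tau\to\mathcal E$, missing $u(\lambda)$ if $\lambda\in F$.

The curves in some neighbourhood of $\lambda$ have uniformly bounded Gromov product with $e_\lambda(\tau)$. Otherwise a sequence of curves would converge to $\lambda$ in $P$ and to some $\zeta\in e_\lambda(\tau)$ in $X\cup\partial X$. This would give $\lambda\in\Delta(\zeta)$, contrary to our choice.

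Finitely many of these neighbourhoods cover $C$. For $h\in\Gamma_e$, choose one that contains $h^{-1}o$, and define $\psi=he_\lambda h^{-1}$ on $h\tau$. ∎

### The iteration

Fix an outward map $\psi:M'\to\mathcal{EL}$ of finite type. One exists by Lemma 4.1 and Corollary 3.4.

For any $T\ge1$, Lemma 2.1 gives a continuous map $\varphi:M'\times[T,2T]\to M$ with
$$d\big(\pi\varphi(y,t),\ [\pi y,\psi(y))(t)\big)\le c,$$
where $c$ is independent of $T$. Construct it one skeleton at a time, making the same choice whenever the pattern of $\psi$ and the boundary pattern of $\varphi$ agree. Then $\varphi$ has finitely many patterns. In particular, it moves points a bounded distance in $M$, with a bound depending on $T$.

Let $Y$ be a separable metric space of dimension at most $n$, and let $f_0:Y\to M$ be continuous. Given $f_k$, choose continuous functions $w_k:Y\to[0,1]$ and $t_k:Y\to[T,2T]$. Since $\dim Y\le n$, we can replace $(f_k,w_k)$ by a map $\hat f_k:Y\to M'$, keeping each point in its carrier simplex. Put
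$$f_{k+1}=\varphi(\hat f_k,t_k).$$
Until §7 we simply take $w_k=0$ and $t_k=T$.

Write $x_k=\pi f_k(y)$. Outwardness and hyperbolicity give a constant $C$, independent of $T$, such that
$$\big||x_{k+1}|-|x_k|-t_k(y)\big|\le C,\qquad (x_k|x_{k+1})_o\ge|x_k|-C. \tag{1}$$
Take $T$ much larger than $C$. Then $x_k$ converges to a point $f_\infty(y)\in\mathcal{EL}$. After enlarging $C$, still independently of $T$, we have
$$(x_k|f_\infty(y))_o\ge|x_k|-C. \tag{2}$$
Since each $f_k$ is continuous, (2) shows that $f_\infty:Y\to\mathcal{EL}$ is continuous.

The sequences $f_k(y)$ have uniformly bounded steps in $M$, and $|x_k|$ increases by at least $1$ at each step. We conclude:

**(R)** If every $f_0(y)$ lies within a fixed distance of the orbit of $y_*$ along some $L$-ray, then $f_\infty(Y)$ lies in a single $K_{L'}$.

**Proposition 4.2.** *Every map $e$ from a finite complex of dimension at most $n$ to $\mathcal{EL}$ is a uniform limit of maps that are continuous into $\partial_*$.*

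*Proof.* Use Lemma 2.1 to choose $f_0$ with $\pi f_0(y)$ uniformly close to $[o,e(y))(s)$. Its image is compact, so (R) applies. By (2), $f_\infty$ tends to $e$ as $s\to\infty$. ∎

**Theorem 4.3.** *Let $Y$ be compact metric, and let $Y_0\subset Y$ be closed and nonempty, with $\dim(Y\setminus Y_0)\le n$. Every continuous map $e:Y_0\to\partial_*$ extends continuously over $Y$.*

*Proof.* Choose $L$ with $e(Y_0)\subset K_L$. For $y\notin Y_0$, let $a(y)$ be a nearest point of $Y_0$. By uniform continuity of $e$, there is a continuous function $s:Y\setminus Y_0\to[0,\infty)$, tending to infinity at $Y_0$, such that
$$(e(a)|e(a'))_o\ge s(y)\quad\text{whenever } d(a,a')\le3d(y,Y_0).$$
Let $h(y)$ be the first point of an $L$-ray to $e(a(y))$ with $|h(y)o|\ge s(y)$.

For $y'$ near $y$, we have $d(a(y),a(y'))\le3d(y,Y_0)$. So $h(y)o$ and $h(y')o$ are uniformly close in $X$. By (M2), $h(y)$ and $h(y')$ are uniformly close in $\Gamma$.

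The space $M$ is contractible and cocompact, hence uniformly contractible. The nerve argument of Lemma 2.1 therefore gives a continuous map $f_0:Y\setminus Y_0\to M$ at bounded distance from $y\mapsto h(y)y_*$.

By (R), the resulting map $f_\infty$ takes values in one $K_{L'}$. By (2),
$$(f_\infty(y)|e(a(y)))_o\ge s(y)-\text{const}.$$
Thus $f_\infty$ extends $e$ continuously. ∎

**Proof of Theorem A(1).** Theorem 4.3, applied to discs, gives $(n-1)$-connectivity.

For cohomology, embed $K_L$ in a sphere $S^m$ of large dimension. Triangulate the complement with simplices that shrink near $K_L$. Let $Y$ be the union of $K_L$ and the $n$-skeleton. Then $S^m\setminus Y$ deformation retracts to the dual skeleton, of dimension $m-n-1$. Alexander duality gives $\check H^i(Y;R)=0$ for $i<n$.

By Theorem 4.3, some inclusion $K_L\subset K_{L'}$ factors through $Y$. It therefore induces zero on $\check H^i$ for $i<n$. The result follows from the Milnor exact sequence for a direct limit of compacta:
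$$0\to{\varprojlim}^1\check H^{i-1}(K_L;R)\to\check H^i(\partial_*;R)\to\varprojlim\check H^i(K_L;R)\to0.\qquad∎$$

## 5. Reflections and non-vanishing

Choose the metric on $S$ by gluing pairs of pants along a pants decomposition $\sigma$, with the seams matched. Reflection in the seams is an orientation-reversing isometric involution $\iota$. Its fixed set $\Phi$ is a finite union of geodesics, each closed or running between cusps. Every curve of $\sigma$ is invariant and crosses $\Phi$ twice.

Let $\Sigma\subset P$ be the fixed set of $\iota$. The Hubbard–Masur homeomorphism ([HM], and [Gar] for punctures) identifies $ML$ with the space $\mathbb C^\xi$ of integrable holomorphic quadratic differentials. There $\iota$ acts by an antilinear involution. Hence $(P,\Sigma)$ is a standard pair $(S^{2n+1},S^n)$, and $P\setminus\Sigma\simeq S^n$.

Let $A$ be the set of minimal laminations with at most two transverse intersection points with $\Phi$.

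**Lemma 5.1.** *The set $A$ is saturated and contains no ending lamination, and $\Sigma\subset\Lambda(A)$. Near a point $x\in P$ with support $\sigma$, both $\Sigma$ and $\Lambda(A)$ coincide with the simplex of measures on $\sigma$.*

*Proof.* Transverse intersections persist under small Hausdorff perturbations. This gives condition 1 of saturation.

By recurrence, an element of $A$ other than a curve does not cross $\Phi$ at all. Its boundary curves then do not cross $\Phi$ either, which gives condition 2. Every ending lamination crosses $\Phi$, so none belongs to $A$.

Suppose a leaf of an $\iota$-invariant measured lamination crosses $\Phi$. It does so orthogonally, since otherwise it would cross its mirror image. By recurrence it crosses $\Phi$ again. It is then invariant under two reflections, so it is closed and meets $\Phi$ exactly twice. Thus $\Sigma\subset\Lambda(A)$.

Finally, let $\lambda_k\in\Lambda(A)$ tend to $x$. After passing to a subsequence, each curve $\gamma$ of $\sigma$ lies in the Hausdorff limit of components $\nu_k$ of $\lambda_k$. If $\nu_k\ne\gamma$, then $\nu_k$ winds many times near $\gamma$ and so crosses $\Phi$ many times. Hence $\nu_k=\gamma$ for large $k$, and $\lambda_k$ has support $\sigma$. Conversely, all measures on $\sigma$ lie in $\Sigma$. ∎

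**Proof of Theorem A(2).** The curves in $A$ form a bounded subset of $X$. Choose mapping classes $h_1,h_2,\dots$ so that no curve of $h_i\sigma$ belongs to $h_lA$ for $l\ne i$. Choose homotopy equivalences $q_l:P\setminus h_l\Sigma\to S^n$.

Fix $m$ and put $A'=h_1A\cup\dots\cup h_mA$. Near $h_ix$, the set $\Lambda(A')$ is again just the simplex of $h_i\sigma$. Indeed, components whose Hausdorff limit contains a curve of $h_i\sigma$ cannot lie in the saturated set $h_lA$ for $l\ne i$, so the last paragraph of the previous proof applies.

A small sphere linking $h_i\Sigma$ at $h_ix$ is therefore a map $f_i:S^n\to P\setminus\Lambda(A')$. With suitable orientations, $\deg(q_lf_i)=\delta_{il}$ for $i,l\le m$.

Let $\mathcal V$ consist of the sets $V\cap P$, where $V$ is convex and open in the ambient Euclidean space and $r_P(V)$ misses $\Lambda(A')$. This family is admissible.

By Proposition 3.2, $f_i$ is homotopic in $P\setminus\Lambda(A')$ to a $\mathcal V$-lift of a map $e_i:S^n\to\mathcal{EL}$. By Proposition 4.2, we may assume that $e_i$ is continuous into $\partial_*$. The straight-line homotopy, followed by $r_P$, joins this lift to $je_i$ in $P\setminus\Lambda(A')$. Therefore
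$$\deg(q_l\,j\,e_i)=\delta_{il}.$$
Since $m$ is arbitrary, this proves both assertions for $\partial_*$.

The closed map $u$ has compact contractible fibres. By the Vietoris–Begle theorem, it induces an isomorphism on Čech cohomology. So the classes on $F$ defined by the $q_l$ descend to $\mathcal{EL}$, and they have the same values $\delta_{il}$ on the spheres $e_i$. This proves the assertions for $\mathcal{EL}$. ∎

## 6. Dimension

Put $k=\xi$ if $g\le1$, and $k=4g-5+p$ if $g\ge2$. Note that $k=\xi$ also when $g=2$.

**Proposition 6.1.** *The space $M$ has an open cover of multiplicity at most $k+1$ whose members have $\pi$-images of uniformly bounded diameter.*

*Proof.* Suppose $g\le1$. The Birman sequences express $\Gamma$ as an iterated extension of $\xi$ finitely generated free groups. So $\Gamma$ has a finite classifying complex of dimension $\xi$. Map $M$ equivariantly to its universal cover and pull back the open stars.

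Suppose $g\ge2$. The image $\Gamma_0$ of $\Gamma$ in the mapping class group of the closed surface $S_g$ is torsion-free. It has a finite classifying space and cohomological dimension $4g-5\ge3$ [Har]. By Eilenberg–Ganea and Wall, it acts freely and cocompactly on a contractible simplicial complex $B$ of dimension $4g-5$.

Choose an equivariant map $B\to\mathcal T(S_g)$, and let $E\to B$ be the pullback of $\mathcal T\to\mathcal T(S_g)$. The fibre $G$ is the universal cover of the space of ordered configurations of $p$ points in $S_g$. The space $E$ is contractible, and $\pi$ is defined on it. An equivariant map $M\to E$ changes $\pi$ by a bounded amount, so it suffices to cover $E$.

**The fibre.** Choose $p+1$ disjoint parallel essential closed annuli $R_0,\dots,R_p$ in $S_g$. Let $V_l$ be the open set of configurations that miss $R_l$. By the pigeonhole principle, these $p+1$ sets cover the configuration space.

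Each component of an intersection of the $V_l$ is a product of configuration spaces of incompressible subsurfaces. By the Fadell–Neuwirth fibrations, it is aspherical and $\pi_1$-injective. So the components of the preimages of the $V_l$ form an open cover $\mathcal C$ of $G$ of multiplicity at most $p+1$, and all components of intersections are contractible.

Let $G'$ be the nerve, with one simplex for each component of an intersection. It has dimension at most $p$. The nerve lemma gives maps $a:G\to G'$ and $b:G'\to G$, and a homotopy $H$ from the identity to $ba$. The usual construction proceeds simplex by simplex, so each track of $H$ lies in a union of members of $\mathcal C$ that have a common point.

Over each simplex $\tau$ of $B$, choose a trivialization $E|_\tau=\tau\times G$ from a continuous family of complex structures on $S_g$. Do this for orbit representatives and translate. Then $\pi(\tau\times V)$ has uniformly bounded diameter for $V\in\mathcal C$. Indeed, on this set the core of the relevant annulus $R_l$ is a fixed curve of $S$ with uniformly bounded extremal length.

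**Replacing the fibres.** Let $E_i$ be the part of $E$ over the $i$-skeleton of $B$. We construct inductively spaces $E_i'$, continuous maps $\alpha_i:E_i\to E_i'$, and $c_i$-continuous functions $\pi':E_i'\to X$, with $d(\pi'\alpha_i,\pi)$ bounded.

For each $i$-simplex $\tau$, attach $\tau\times G'$ to $E'_{i-1}$ by
$$(x,z)\mapsto\alpha_{i-1}(x,b(z)),\qquad x\in\partial\tau.$$
Over the interior of $\tau$, put $\pi'(x,z)=\pi(x,b(z))$. Over a collar of $\partial\tau$, define $\alpha_i$ by $H$ followed by $\alpha_{i-1}$. Identify the rest of $\tau$ with $\tau$, and use $\mathrm{id}\times a$ there. The bounds in the previous paragraph give the required properties.

The final space $E'$ is obtained by finitely many adjunctions of normal spaces, so it is normal. It is a countable union of compact metrizable sets of dimension at most $4g-5+p=k$. Hence it is paracompact and has dimension at most $k$. Choose an open cover of $E'$ with uniformly bounded $\pi'$-images, refine it to multiplicity $k+1$, and pull it back. ∎

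**Proof of Theorem B.** We first show that $\dim(\mathcal{EL}\times[0,1])\le k$. Use a visual metric $d_\infty$ comparable to $\exp(-a(\cdot|\cdot)_o)$. Given an open cover of the product, choose a positive continuous function $\epsilon$ such that each ball of radius $\epsilon(\eta)$ about $(\eta,t)$ lies in a member.

Let $r$ be a small positive $1$-Lipschitz function on $\mathcal{EL}$, and put $s=-a^{-1}\log r$. By Lemma 2.1, there is a continuous map $f:\mathcal{EL}\times[0,1]\to M$ with $\pi f(\eta,t)$ uniformly close to
$$[o,\eta)\big((2+t)s(\eta)\big).$$
Suppose that $f(\eta,t)$ and $f(\eta',t')$ lie in one member of the cover from Proposition 6.1. Then, for a constant $C$ independent of $r$,
$$|(2+t)s(\eta)-(2+t')s(\eta')|\le C,\qquad d_\infty(\eta,\eta')\le Cr(\eta)^2.$$
For small $r$, the second inequality gives $|s(\eta)-s(\eta')|\le1$. The first then gives $|t-t'|\le(C+3)/s(\eta)$.

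Every positive continuous function has a positive $1$-Lipschitz minorant. So we may take $r$ small enough, relative to $\epsilon$, that the pulled-back cover refines the given one.

Since $\dim(Y\times[0,1])=\dim Y+1$ [Mo], we obtain $\dim\mathcal{EL}\le k-1$. The countable closed sum theorem gives $\dim\partial_*=\sup_L\dim K_L\le\dim\mathcal{EL}$. The lower bound follows from Theorem A(2). ∎

## 7. The homeomorphism types in genus at most two

Throughout this section $g\le2$. Thus Proposition 6.1 holds with $k=\xi$.

### The Nöbeling space

**Lemma 7.1.** *There is a constant $c$ such that, for every finite subcomplex $K\subset M^{(n)}$ and every compact $Q\subset\mathcal T$, there is a continuous map $f:K\to\mathcal T\setminus Q$ with $d(\pi f,\pi)\le c$.*

*Proof.* It suffices to map into $M\setminus Q$, since we can then push slightly along a collar.

If $g\le1$ or $(g,p)=(2,0)$, then $\partial M$ is $(n-1)$-connected [Har]. In these cases an equivariant map $M^{(n)}\to\partial M$ exists and proves the lemma.

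In the remaining case, $n\ge3$ and $\partial M$ is $(n-2)$-connected [Har]. Choose an equivariant map $\theta:M\to M$ that fixes $\partial M$ and sends $M^{(n-1)}$ into $\partial M$. Call a subset of $M$ *small* if its $\pi$-image is bounded.

Fix an $n$-simplex $\tau$. We will find one small set in which the sphere $\theta(\partial\tau)$ bounds discs missing any prescribed $Q$. There are finitely many orbits of simplices, so this suffices.

Let $J_0$ be a finite subcomplex containing $\theta(\tau)$. By Proposition 6.1 and Lemma 2.1, the identity of $M$ is homotopic, with uniformly small tracks, to a map that factors through a nerve of dimension at most $\xi$. Consequently, for a sufficiently large small subcomplex $J$, the inclusion
$$(M,M\setminus J)\to(M,M\setminus J_0)$$
factors up to homotopy through a pair of dimension at most $\xi$. It therefore induces zero on $H^{\xi+1}$.

We have $\dim M-(\xi+1)=n$. By Poincaré–Lefschetz duality, the relative cycle $\theta(\tau)$ bounds a locally finite chain in $J$ modulo $\partial M$. Subtract the boundary of a large finite part of this chain. This shows that $\theta(\tau)$ is homologous in $(J,J\cap\partial M)$ to a finite relative cycle $\sum a_i\tau_i$ in which every $\theta(\tau_i)$ misses $Q$.

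It follows that $\theta(\partial\tau)$ is homologous to $\sum a_i\theta(\partial\tau_i)$ in a small subcomplex $J'\subset\partial M$ that does not depend on $Q$.

Form $J''$ by coning off the $(n-2)$-skeleton of $J'$. It is $(n-2)$-connected. The inclusion of $J'$ extends to a map $J''\to\partial M$ with small image: apply Lemma 2.1 to the cone, then cellular approximation, then $\theta$.

By the Hurewicz theorem, the homology relation between the spheres holds in $\pi_{n-1}(J'')$. So $\theta(\partial\tau)$ bounds a disc in the union of the image of $J''$ and the discs $\theta(\tau_i)$. This union misses $Q$ and lies in a small set independent of $Q$. ∎

**Proof of Theorem C(1).** We use Nagórko's characterization [Na] in the form given in [HP, §2]. A Polish space is the $n$-dimensional Nöbeling space if it has dimension $n$, is $(n-1)$-connected and locally $(n-1)$-connected, and has the following property.

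**(LF)** For every open cover $\mathcal U_0$, every sequence of maps $e_i$ from $[0,1]^n$ has a $\mathcal U_0$-close sequence whose images form a locally finite family.

Only (LF) remains to be proved. Choose an open cover $\mathcal U$ such that any two intersecting members lie in one member of $\mathcal U_0$. Let $\varpi$ be a retraction onto $P$ of the ball $\mathcal T\cup P$ with one interior point removed.

Fix a constant $c'$ larger than the combined errors of Lemma 2.1, cellular approximation and Lemma 7.1. For a continuous function $s:\mathcal{EL}\to[0,\infty)$, put
$$Y_\eta=\{y\in\mathcal T:\ d(\pi y,[o,\eta)(s(\eta)))\le c'\},\qquad Y=\bigcup_\eta Y_\eta.$$
By Klarreich's theorem and a partition of unity, we can take $s$ so large that, for each $\eta$, some member of $\widehat{\mathcal U}$ contains both $\varpi(Y_\eta)$ and $\Delta(\eta)$.

The accumulation set $C$ of $Y$ in $P$ misses $F$. Indeed, suppose $y_i\in Y_{\eta_i}$ converges to a point of $\Delta(\zeta)$. Then $\pi y_i\to\zeta$. This forces $\eta_i\to\zeta$ and $s(\eta_i)\to\infty$, contradicting continuity of $s$.

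By $(\dagger)$, there are closed sets $Z_l'\subset\operatorname{int}Z_l$, for $l\ge1$, such that $C\subset O(Z_l)$ and the interiors of the $Z_l'$ cover $\mathcal{EL}$. For each $i$, choose a compact set $Q_i\subset\mathcal T$ with
$$\varpi(Y\setminus Q_i)\subset O(Z_1\cup\dots\cup Z_i).$$

Lemmas 2.1 and 7.1 give a continuous map $f_i$ with $f_i(t)\in Y_{e_i(t)}\setminus Q_i$ for all $t$. Then $\varpi f_i$ is a $\widehat{\mathcal U}$-lift of $e_i$. Corollary 3.3 provides a map $\mathcal U_0$-close to $e_i$ that misses $Z_1'\cup\dots\cup Z_i'$. The images of these maps form a locally finite family. ∎

### The Menger limit

**Lemma 7.2.** *The complement of a $\sigma$-compact subset of $\mathcal{EL}$ is nonempty and $(n-1)$-connected.*

*Proof.* Apply (LF) to a constant sequence. It shows that every disc of dimension at most $n$ can be approximated by discs missing a given compact set. If the boundary already misses that set, (G2) lets us keep the boundary fixed. Now apply Baire's theorem in the complete space of discs with given boundary. ∎

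**Lemma 7.3.** *Let $E_0,E_1\subset\mathcal{EL}$ be compact, with $E_1\cap\Gamma E_0=\emptyset$. For each $D$, the products $(h\eta_0|\eta_1)_o$ are bounded over all $\eta_i\in E_i$ and all $h\in\Gamma$ with $|ho|\le D$.*

*Proof.* Otherwise compactness gives $\eta_0\in E_0$, $\eta_1\in E_1$ and elements $h_i$ with $|h_io|\le D$ and $h_i\eta_0\to\eta_1$. There are infinitely many distinct $h_i$, because $\eta_1\notin\Gamma E_0$.

Fix $t$. For all large $i$ and $l$, the element $h_l^{-1}h_i$ moves both $o$ and $[o,\eta_0)(t)$ by an amount bounded in terms of $D$ alone. For large $t$ this contradicts acylindricity. ∎

**Proposition 7.4.** *Let $Y$ be compact metric with $\dim Y\le n$, and let $Y_0\subset Y$ be closed and nonempty. Every embedding $e:Y_0\to\partial_*$ extends to an embedding of $Y$.*

*Proof.* We repeat the proof of Theorem 4.3, choosing the data of the iteration more carefully. Let $e(Y_0)\subset K_L$. Choose $L'$ so that every tail of an $L$-ray translates to an $L'$-ray.

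First define $\psi$ on $M^{(n)}\times\{0\}$. Let $E_0$ be the compact union of $K_{L'}$ and the images of the patterns of $\psi$ on a finite set of orbit representatives.

By Lemmas 7.2 and 4.1, we can define $\psi$ on $M^{(n)}\times\{1\}$ with values outside $\Gamma E_0$. Let $E_1$ be the corresponding union of pattern images. Extend $\psi$ over $M'$ by Lemma 4.1. In the rest of the proof, "bounded" means bounded independently of $T$.

Choose the functions $w_k$ on $Y\setminus Y_0$ with two properties. We have $w_k\equiv1$ infinitely often. For any distinct $y,y'$, we have $(w_k(y),w_k(y'))=(0,1)$ infinitely often. Such functions exist by second countability and Urysohn's lemma.

Choose a continuous function $\ell$ on $M$ at bounded distance from $|\pi(\cdot)|$. Let $t_k(y)$ be the point of $[T,2T]$ nearest to
$$\tfrac32T(k+1)-\ell(f_k(y)).$$
By (1), each step reduces the absolute value of $\ell(f_k(y))-\frac32Tk$ by $T/2$, or reduces it to zero, up to a bounded error. So for each $y$ and all sufficiently large $k$, the difference $|x_k|-\frac32Tk$ is bounded.

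Put $\zeta=f_\infty(y)$ and $\eta_k(y)=\psi(\hat f_k(y))$. By (2), for large $k$ the point $x_k$ is at bounded distance from $[o,\zeta)(\frac32Tk)$. Also, $x_{k+1}$ is at bounded distance from both $[x_k,\zeta)$ and $[x_k,\eta_k(y))$. Hence
$$(\eta_k(y)|\zeta)_{x_k}\ge T-\text{const}. \tag{3}$$
If $w_k(y)=i\in\{0,1\}$, then $\eta_k(y)\in hE_i$ for some $h$ with $ho$ at bounded distance from $x_k$.

Suppose $y\ne y'$ have the same limit $\zeta$. Choose a large $k$ with $w_k(y)=0$ and $w_k(y')=1$. By (3), a translate of $E_0$ and a translate of $E_1$, both based near $x_k$, contain points whose Gromov product at $x_k$ is at least $T-\text{const}$. For large $T$, this contradicts Lemma 7.3.

Suppose instead that $\zeta=f_\infty(y)$ lies in $K_L$. An $L$-ray to $\zeta$ passes at bounded distance from $x_k$. So $\zeta\in hK_{L'}\subset hE_0$ for some $h$ with $ho$ near $x_k$. Taking $k$ large with $w_k\equiv1$ gives the same contradiction.

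For large $T$ the extension is therefore injective, and hence an embedding. ∎

**Proof of Theorem C(2).** Both $\partial_*$ and $\mu^n_\infty$ are direct limits of increasing sequences of metric compacta of dimension at most $n$.

Both also have the extension property of Proposition 7.4. For $\mu^n_\infty$, a compact subset lies in one stage and is a Z-set in the next. By Bestvina [Be], a Z-embedding of $Y_0$ in the Menger compactum extends to an embedding of $Y$.

Now use the back-and-forth argument, as in [Sa]. Start by matching one point of each space. Extend this to an embedding of a stage of $\partial_*$ in a stage of $\mu^n_\infty$. Extend its inverse to an embedding of a later stage of $\mu^n_\infty$ in a later stage of $\partial_*$, and continue alternately. The two resulting maps are mutually inverse and continuous on every stage. They are therefore homeomorphisms. ∎
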